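\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\ep}{\epsilon}
\newcommand{\HUL}{{\bf HUL}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Smooth embeddings of asymptotically $h$-expansive systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A topological dynamical system (TDS) is called {\it smoothable} if it is conjugate to the restriction of a $C^\infty$ diffeomorphism of a closed manifold to a compact invariant set. Such a system is finite-dimensional and, by the work of Yomdin and Buzzi, asymptotically $h$-expansive.

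We prove the converse for every TDS without periodic points. Thus an aperiodic TDS is smoothable if and only if it is finite-dimensional and hereditarily uniformly lowerable. Moreover, for each $d$ there is a single $C^\infty$ diffeomorphism whose $q$-th iterate contains every aperiodic asymptotically $h$-expansive TDS of dimension at most $d$ and entropy at most $q$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper a {\it topological dynamical system} (TDS) is a pair $(X,T)$, where $T$ is a homeomorphism of a compact metric space $X$. It is {\it aperiodic} if it has no periodic point. Huang, Ye and Zhang \cite{HYZ} studied how entropy can be lowered by passing to subsets. They called a TDS {\it hereditarily uniformly lowerable} (\HUL) if, inside every non-empty compact set $K$, each value in $[0,h(T,K)]$ is the entropy of a compact set with at most one limit point. They proved that this is equivalent to the asymptotic $h$-expansiveness of Misiurewicz \cite{Mi}. The same class consists of the systems with a principal symbolic extension \cite{BFF,BD}.

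Much of the interest in this class comes from smooth dynamics. Building on Yomdin \cite{Yo}, Buzzi \cite{Bu} showed that every $C^\infty$ self-map of a compact manifold is asymptotically $h$-expansive, and hence so are its sub-systems. We ask whether this is all that smoothness imposes.

\begin{defn}
A TDS $(X,T)$ {\it embeds} in a map $f:Y\to Y$ if there is a continuous injection $\iota:X\to Y$ with $\iota\circ T=f\circ\iota$. It is {\it smoothable} if it embeds in a $C^\infty$ diffeomorphism of a closed manifold.
\end{defn}

\begin{ques}\label{q1}
Is each finite-dimensional \HUL\ TDS smoothable?
\end{ques}

\begin{ques}\label{q2}
Can one diffeomorphism serve for all such systems with given bounds on dimension and entropy?
\end{ques}

Question \ref{q1} is a topological counterpart of the smooth realization problem of ergodic theory, for which a counterexample was recently announced in \cite{OAI}. The positive results known to us concern particular classes. Subshifts lie in horseshoes, and there are smooth constructions of odometers \cite{GST}, of solenoids \cite{CH} and of minimal sets on hereditarily indecomposable continua \cite{Ha,BCO}. Boro\'nski, Kupka and Oprocha \cite{BKO} embedded every minimal Cantor system in a differentiable interval map, which in general cannot be $C^1$. In the other direction, Luo and Yang \cite{LY} proved that $C^{1+\alpha}$ regularity already forces a symbolic extension, as conjectured in \cite{DN}. Burguet, Liao and Yang \cite{BLY} showed that the convergence in Buzzi's theorem can be arbitrarily slow.

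Periodic points give an elementary local obstruction (Example \ref{ex}). We show that without them both questions have affirmative answers, in every dimension. Namely, {\it an aperiodic TDS is smoothable iff it is finite-dimensional and asymptotically $h$-expansive} (Theorem \ref{main}). Moreover, {\it for each $d$ there is one $C^\infty$ diffeomorphism $F$ such that every aperiodic asymptotically $h$-expansive TDS of dimension at most $d$ and entropy at most $q\in\N$ embeds in $F^q$} (Theorem \ref{universal}). No minimality is assumed, and the space may be connected. For instance, every minimal homeomorphism of a torus is smoothable if it has zero entropy, or if it is uniquely ergodic with finite entropy.

Let us describe the idea. The map $F$ combines a complex H\'enon recurrence $t_n^2-J(t_{n-1}+t_{n+1})=B_n$ with finitely many nearly neutral coordinates, one of which is added to $B_n$. When $B_n$ is at distance $r^2$ from a suitable critical value, there are two choices for $t_n$, about $2r$ apart. So the orbit carries a free bit at scale $r$. These bits trigger tiny moves of the neutral coordinates, and the moves are used to create rarer bits at a smaller scale. Asymptotic $h$-expansiveness guarantees that the resulting hierarchy of bits suffices to record a point of $X$.

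The main difficulty is that on a connected space a bit must pass continuously from $0$ to $1$. We achieve this by leading $B_n$ once around the critical value. In finite dimension such passages can be made very rare along each orbit. The bits of the next scale can then control them, by sending a message addressed to the time at which the passage occurs.

Several ingredients are borrowed. General position along orbits goes back to Kulesza \cite{Ku} and Lindenstrauss \cite{Li}, and the marker lemma is due to Gutman \cite{Gu} and Szab\'o \cite{Sz}. The recurrence is treated near the anti-integrable limit of \cite{AA}. Producing small-scale entropy near tangencies is a familiar device \cite{DN,BLY}, and undoing a computation by running it backwards is Bennett's trick \cite{Be}.

\medskip
The paper has the following plan. Section 2 collects the tools on entropy and dimension. In section 3 we solve the recurrence, and in section 4 we define the diffeomorphism. Section 5 codes a TDS by bits, and section 6 shows that the codes are true orbits. The main theorems and an example are in section 7.

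\section{Preliminary}

\subsection{Asymptotic $h$-expansiveness}\

Let $(X,T)$ be a TDS and put $\dist_n(x,y)=\max_{0\le i<n}\dist(T^ix,T^iy)$. Write $h(T,K)$ for the topological entropy of a subset $K$, and set
$$h_T^*(\delta)=\sup_{x\in X}h\big(T,\{y:\dist(T^nx,T^ny)\le\delta\text{ for all }n\ge0\}\big).$$
The TDS is {\it asymptotically $h$-expansive} if $h^*_T(\delta)\to0$ as $\delta\to0$.

\begin{lem}\label{colour}
Let $0<\delta'\le\delta$ and $h>h_T^*(2\delta)$. For each large $n$ there is a finite open cover of $X$, whose members are labelled by binary strings of length $\lceil2nh\rceil$, with the following property. If $x,y$ lie in members with equal labels and $\dist_n(x,y)\le\delta$, then $\dist_n(x,y)\le\delta'$.
\end{lem}
\begin{proof}
Let $E$ be a maximal $(n,\delta'/3)$-separated set. By \cite[Proposition 2.2]{Bo}, for large $n$ every closed $\dist_n$-ball of radius $2\delta$ has an $(n,\delta'/6)$-spanning set with at most $e^{nh}$ elements. So it contains at most $e^{nh}\le2^{2nh}$ points of $E$. Label $E$ greedily, giving different labels to distinct points at $\dist_n$-distance at most $2\delta$. The open $\dist_n$-balls of radius $\delta'/2$ about the points of $E$ form the required cover.
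\end{proof}

\subsection{Aperiodic systems of finite dimension}\

From now on $d\ge1$ is fixed, and
$$C_0=6(d+1)^2,\qquad D=d^2(d+1).$$
In this subsection $(X,T)$ is aperiodic and $\dim X\le d$. We use two facts about a compact metric space of dimension at most $d$. Every continuous map from it to $\R^{d+1}$ is a uniform limit of maps omitting $0$ \cite{HW}. Every open cover has a finite closed refinement that splits into $d+1$ disjoint families \cite{Os}.

A set $E\subseteq X$ is {\it $N$-sparse} if $E\cap T^nE=\emptyset$ for $0<|n|\le N$. It is {\it $G$-syndetic} if it meets every orbit segment of length $G$. By compactness, a closed $N$-sparse set has a closed $N$-sparse neighborhood, and an open $G$-syndetic set contains a closed $G$-syndetic set. A {\it cell} is a pair consisting of an open set $U$, the {\it core}, and a closed set $K$, the {\it support}, with $\overline U\subseteq\operatorname{int}K$.

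\begin{lem}\label{generic}
Finitely many continuous real functions on $X$ can be uniformly approximated by continuous functions $f_i$ such that, for each $x$, at most $d$ pairs $(n,i)$ with $n\in\Z$ satisfy $f_i(T^nx)=0$. Given $R$, there is then $\lambda>0$ such that, for each $x$, at most $d$ pairs with $|n|\le R$ satisfy $|f_i(T^nx)|\le\lambda$.
\end{lem}
\begin{proof}
Fix distinct pairs $(n_0,i_0),\dots,(n_d,i_d)$, and a closed set $V$ so small that the sets $T^nV$, $n\in\{n_0,\dots,n_d\}$, are disjoint. By Tietze's theorem the functions $f_{i_j}\circ T^{n_j}$ can be perturbed independently on $V$. Hence the tuples $(f_i)$ for which they have no common zero on $V$ form an open dense set. Countably many such conditions give the first assertion, by Baire's theorem. The second follows by compactness.
\end{proof}

We include a proof of the marker lemma of \cite{Gu,Sz} in the form we need.

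\begin{lem}\label{marker}
For each $N\in\N$ there is an open set which is $N$-sparse and $(d+1)(2N+1)$-syndetic.
\end{lem}
\begin{proof}
Put $G=(d+1)(2N+1)$. Cut $\{0,\dots,G-1\}$ into intervals $I_0,\dots,I_d$ of length $2N+1$, with midpoints $n_j$. Cover $X$ by finitely many closed $2G$-sparse sets. It suffices to show that, for each such set $V$, a closed $N$-sparse set $M$ can be enlarged to one which every point of $V$ visits at a time in $[0,G)$.

By Lemma \ref{generic} there is an open $O\supseteq M$ such that $\overline O$ is $N$-sparse and each orbit meets $\partial O$ at most $d$ times. Let $E$ be the closed set of points of $V$ which do not visit $O$ during $[0,G)$. Each point of $E$ avoids $\overline O$ during some $I_j$, and this is an open condition. So $E$ is a union of closed sets $E_j$ whose points avoid $\overline O$ during $I_j$. The set $\overline O\cup\bigcup_jT^{n_j}E_j$ is the desired enlargement.
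\end{proof}

\begin{lem}\label{select}
Let $A$ be an open $G$-syndetic set, $\cU$ an open cover of $A$, and $N\ge G$. There are finitely many cells with disjoint supports, each contained in $A$ and in a member of $\cU$, such that the union of the supports is $N$-sparse and the union of the cores is $C_0N$-syndetic.
\end{lem}
\begin{proof}
Take $O$ from Lemma \ref{marker} for $2N$. Cover $X$ by finitely many sets $\{f_i>0\}$, with $(f_i)$ as in Lemma \ref{generic}, such that $T^{n_i}\{f_i>0\}$ lies in $A$ and in a member of $\cU$ for some $0\le n_i<G$. Put
$$O_i=O\cap\{f_i>0\}\cap\bigcap_{j<i}\{f_j<0\}.$$
All but at most $d$ visits of an orbit to $O$ are visits to $\bigcup_iO_i$. Thus the open sets $T^{n_i}O_i$ are disjoint, and their union is $N$-sparse and $C_0N$-syndetic. Take a closed $C_0N$-syndetic subset of this union. Its trace on each $T^{n_i}O_i$ is compact, and can be thickened to a cell inside that set.
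\end{proof}

\begin{lem}\label{tracks}
Let $(f_s)_{s\in\Sigma}$ be finitely many continuous functions and $R\in\N$. Suppose that, for each $x$, at most $d$ pairs $(n,s)$ with $|n|\le3^{d+1}R$ satisfy $|f_s(T^nx)|\le2d+1$. Let $\cU$ be an open cover of
$$Z=\{(s,x)\in\Sigma\times X:|f_s(x)|\le1\}.$$
Then $Z$ is covered by the cores of finitely many cells of $\Sigma\times X$, each supported in a member of $\cU$, which can be divided into $D$ classes, called {\em tracks}, with the following property. If $(s,x)$ and $(s',T^nx)$, $|n|\le R$, lie in supports of cells on one track, then $n=0$, $s=s'$ and the cells coincide.
\end{lem}
\begin{proof}
For $1\le j\le d$ put
\begin{align*}
A_j(x)&=\{(n,s):|n|\le3^jR,\ |f_s(T^nx)|<2j\},\\
A_j'(x)&=\{(n,s):|n|\le3^{j+1}R,\ |f_s(T^nx)|\le2j+1\}.
\end{align*}
Then $A_1\subseteq A_1'\subseteq A_2\subseteq\dots\subseteq A_d'$ and $\#A_d'\le d$. If $(s,x)\in Z$ then $(0,s)\in A_1(x)$, so $A_j(x)=A_j'(x)$ for some $j$. This equality is an open condition, and $A_j$ is locally constant where it holds.

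Order $\Z\times\Sigma$ lexicographically. Let $O_{j,i}$ consist of those $(s,x)$ for which $A_j(x)=A_j'(x)$ and $(0,s)$ is the $i$-th element of this set. These $d^2$ open sets cover $Z$. If $(s,x)$ and $(s',T^nx)$ lie in $O_{j,i}$ and $|n|\le R$, then translation by $n$ carries $A_j(T^nx)$ onto $A_j(x)$. Hence $(n,s')=(0,s)$.

Finally, take a closed cover of $Z$ which refines $\cU$ and $\{O_{j,i}\}$ and splits into $d+1$ disjoint families, and thicken its members slightly to cells. The track of a cell records its family and one $O_{j,i}$ containing its support.
\end{proof}

\section{A quadratic difference equation}

In this section we solve
\begin{equation}\label{henon}
t_n^2-J(t_{n-1}+t_{n+1})=B_n
\end{equation}
when the equation is nearly degenerate at a hierarchy of indices. Fix $0<\ep\le\frac12$ and put
$$\ep_j=\ep^{j+1},\qquad\sigma_j=2J\ep^{3j},\qquad\DD=\{u\in\CC:|u|<3\}.$$
The number $J>0$ is small in terms of $\ep$, and implied constants depend only on $\ep$.

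A {\it configuration} $\cD$ consists of bounded complex sequences $B,a,\zeta$ and sets $\Z=S_0\supseteq S_1\supseteq\cdots$, subject to the following conditions. Each $S_j$ is empty or meets every interval of some fixed length. No two consecutive points of $S_j$ both lie in $S_{j+1}$. We have $|a_n|\le\frac12$ for all $n$. If $n$ has {\it level} $j$, that is $n\in S_j\setminus S_{j+1}$, then $\ep_j\le|\zeta_n|\le\ep_{j-1}$. On $\bigcap_jS_j$ we have $\zeta_n=0$.

A sequence $t$ is an {\it admissible solution on $I\subseteq\Z$} if for each $n\in I$ it satisfies \eqref{henon} and
$$|t_n-a_n-\zeta_n|\le|\zeta_n|/10.$$

Suppose that any values in $\DD$ prescribed on $S_j$ extend uniquely, and holomorphically, to an admissible solution on $\Z\setminus S_j$. For $j=0$ this is trivial. In a gap of $S_j$ the solution depends only on the two end values. So for $q\in S_j$, with neighbors $q^-<q<q^+$ in $S_j$, we may define a holomorphic function on $\DD^3$ by
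$$Q_q^j(t_{q^-},t_q,t_{q^+})=t_q^2-J(t_{q-1}+t_{q+1}).$$
It differs from $t_q^2$ by at most $6J$. By Cauchy's estimates, $Q^j_q(0,\cdot,0)$ has second derivative $2+O(J)$ on $\{|u|\le2\}$. It has there a unique critical point $c_q^j=O(J)$, with critical value $v_q^j=O(J)$. If two such functions differ by at most $\delta$ on $\DD$, then their critical points and values differ by $O(\delta)$.

\begin{defn}
$\cD$ is {\it tuned at level $j$} if every $q$ of level $j$ satisfies
$$|a_q-c_q^j|\le|\zeta_q|/100,\qquad|B_q-v_q^j-\zeta_q^2|\le|\zeta_q|^2/100.$$
It is {\it tuned} if it is tuned at all levels.
\end{defn}

The next lemma shows that this definition makes sense level by level.

\begin{lem}\label{eliminate}
Let $\cD$ be tuned at the levels below $j$. Then any values in $\DD$ on $S_j$ extend uniquely to an admissible solution on $\Z\setminus S_j$, also when $S_j=\emptyset$. The solution is holomorphic in these values and $1$-Lipschitz for the supremum norm. The function $Q^j_q(u_-,u,u_+)$ is $\sigma_j$-Lipschitz in $(u_-,u_+)$, and
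\begin{equation}\label{lag}
|Q^j_q(u_-,u,u_+)-Q^i_q(0,u,0)|\le3\sigma_i\qquad(i\le j).
\end{equation}
A tuned configuration has at most one admissible solution on $\Z$.
\end{lem}
\begin{proof}
The case $j=0$ is clear. Assume the statement for $j$, and let $\cD$ be tuned at level $j$. Take $q$ of level $j$, fix $u_\pm\in\DD$, and write $Q(u)=Q^j_q(u_-,u,u_+)$. We have $Q'(u)=2(u-c_q^j)(1+O(J))+O(\sigma_j)$, and $\sigma_j=O(J|\zeta_q|^2)$. Hence on the disc $|u-a_q-\zeta_q|\le|\zeta_q|/5$,
\begin{equation}\label{slope}
|Q'(u)-2\zeta_q|\le|\zeta_q|/2,\quad\text{and so}\quad|Q(u)-Q(u')|\ge\ep_j|u-u'|.
\end{equation}
Similarly $|Q(a_q+\zeta_q)-B_q|\le|\zeta_q|^2/25$. Thus $u\mapsto u-(Q(u)-B_q)/(2\zeta_q)$ is a $\frac14$-contraction of the admissible disc into itself. Its fixed point $\phi_q(u_-,u_+)$ is holomorphic, and is $(\sigma_j/\ep_j)$-Lipschitz by \eqref{slope}.

Given values on $S_{j+1}$, it remains to solve $t_q=\phi_q(t_{q^-},t_{q^+})$ for all $q$ of level $j$. This is a contraction for the supremum norm. Its unique solution is holomorphic and $(\sigma_j/\ep_j)$-Lipschitz in the given values. The $S_j$-neighbors of a point of $S_{j+1}$ have level $j$. So $Q^{j+1}_q$ is Lipschitz in its outer variables with constant $\sigma_j^2/\ep_j\le\sigma_{j+1}$. This completes the induction.

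Each value $Q^j_q(u_-,u,u_+)$ is of the form $Q^i_q(u_-',u,u_+')$, which gives \eqref{lag}. Two admissible solutions on $\Z$ differ by at most $\ep_{j-1}$ on $S_j$, hence everywhere. As $j$ is arbitrary, they coincide.
\end{proof}

\begin{lem}\label{compare}
Let $\cD,\tilde\cD$ have the same sets $S_0,\dots,S_j$ and be tuned at the levels below $j$. Suppose that $|a_n-\tilde a_n|$ and $|\zeta_n-\tilde\zeta_n|$ are at most $\ep_i/100$ whenever $n$ has level $i<j$. Then $|Q^j_q-\tilde Q^j_q|=O(J\|B-\tilde B\|_\infty)$ on $\DD^3$.
\end{lem}
\begin{proof}
Put $\delta=\|B-\tilde B\|_\infty$ and $\delta_i=\sup|Q^i_q-\tilde Q^i_q|$, so that $\delta_0=0$. Let $i<j$ and prescribe the same values on $S_{i+1}$ for both configurations. Let $\lambda$ be the supremum of $|t_q-\tilde t_q|$ over the points of level $i$. Both $t_q$ and $\tilde t_q$ lie in the disc of \eqref{slope}, so $\ep_i\lambda\le\delta+\delta_i+\sigma_i\lambda$. Also $\delta_{i+1}\le\delta_i+\sigma_i\lambda$. Hence $\delta+\delta_{i+1}\le(1+2\sigma_i/\ep_i)(\delta+\delta_i)$. The lemma follows, since $\sum_i\sigma_i/\ep_i=O(J)$.
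\end{proof}

\section{The model diffeomorphism}

In this section we define a diffeomorphism which depends only on $d$.

\subsection{Writing and testing an address}\

Fix a non-decreasing $C^\infty$ function $\chi:\R\to[0,1]$, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. A {\it register} is a copy of $\mathcal R=\R^{3D+2}$ with the maximum norm. Its coordinates are $y_{j,1},y_{j,2},e_j$, for each track $1\le j\le D$, and $p=(p_0,p_1)$. Put
$$\psi(e)=(\chi(-e),\chi(e)),\quad\omega(p)=\chi(p_0+p_1),\quad g(p)=\chi(\tfrac12+p_1-p_0).$$
Later $\omega(p)$ will indicate whether a message has arrived, and $g(p)$ will be its content. For $y=y_{j,i}$ define the vector fields
\begin{gather*}
Y^\pm_{j,i}=(\log3)(y\mp1)\chi(2-|y|)\,\partial_y,\qquad\tilde Y^\pm_{j,i}=\chi(10|e_j|)\,Y^\pm_{j,i},\\
P_{j,i}=\chi(1-|y|)\,\psi(e_j)\cdot\partial_p.
\end{gather*}

A {\it word} is a finite list of vector fields with durations, which equal $1$ unless specified. To run a word is to apply the flows in the listed order. An {\it initial part} is obtained by stopping at any moment. An {\it address} is a string $\gamma\in\{+,-\}^\ell$. We use two kinds of words.

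A {\it writing word} on track $j$ is given by two addresses and a sign. For $i=1,2$, with $\gamma$ the $i$-th address, it runs $-Y_{j,i}^{\gamma_\ell},\dots,-Y_{j,i}^{\gamma_1}$. It ends with $\pm\partial_{e_j}$, according to the sign.

The {\it test word} of an address $\gamma$ runs, for each $(j,i)$ in turn,
$$\tilde Y_{j,i}^{\gamma_1},\dots,\tilde Y_{j,i}^{\gamma_\ell},\ P_{j,i},\ -\tilde Y_{j,i}^{\gamma_\ell},\dots,-\tilde Y_{j,i}^{\gamma_1}.$$

\begin{lem}\label{address}
Start from $z\in\mathcal R$ with $\|z\|\le1/100$. On some of the tracks run an initial part of one writing word each. Then run an initial part of the test word of $\gamma$, all addresses having the same length $\ell$. The result has norm at most $2D+1$, and $p$ has increased by
$$\sum\theta_{j,i}\,\psi(e_j).$$
Here $e_j$ is the final value, $\theta_{j,i}$ is the time for which $P_{j,i}$ has run, and the sum is over those $(j,i)$ for which track $j$ has a writing word with $i$-th address $\gamma$. Moreover, for fixed initial $e_j$, the final $y_{j,i}$ is a $1$-Lipschitz function of the initial $y_{j,i}$.
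\end{lem}
\begin{proof}
The flow of $-Y^\pm_{j,i}$ contracts $[-1,1]$ affinely, and at time one maps it onto $\pm[\frac13,1]$. So distinct addresses send $[-1,1]$ onto disjoint intervals, with ratio $3^{-\ell}$. If $\pm\partial_{e_j}$ has not started, then $|e_j|\le1/100$ and the fields $\tilde Y^\pm_{j,i},P_{j,i}$ vanish. Otherwise both addresses have been written completely. If $\psi(e_j)\ne0$ then $\tilde Y^\pm_{j,i}=Y^\pm_{j,i}$. In that case, while $P_{j,i}$ runs, $y_{j,i}$ has its initial value if the written address is $\gamma$, and lies outside $[-1,1]$ if not. This gives the formula. The norm bound follows, as $|y_{j,i}|,|e_j|\le2$.

Finally, the $y$-derivative of $(y\mp1)\chi(2-|y|)$ is at most $1$. On $y_{j,i}$ an initial part of the test acts as an initial part of $\tilde Y^{\gamma_1}_{j,i},\dots,\tilde Y^{\gamma_\ell}_{j,i}$. It therefore expands by at most $3^\ell$, and it is trivial unless the address is complete.
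\end{proof}

\subsection{Instructions}\

Put
$$m=22D+11,\quad\ep=2^{-15-m},\quad\ep_k=\ep^{k+1},\quad\beta=\ep^2/4.$$
Then $\beta^3(2D+1)\le1/100$. Let $M$ be a power of $2$ and set
$$\kappa_k=M^{-(k+1)^2},\quad N_0=4,\quad N_k=N_{k-1}\kappa_k^{-2},\quad\ell_k=\log_2N_{k+2}.$$
We take $\tau=J+1/M$ sufficiently small in terms of $d$. From now on the letter $C$ and all implied constants depend only on $d$ and the fixed cut-off functions. In particular, they do not depend on $J$, $M$, $k$ or the TDS. Define the radii
$$r_{k,*}=\ep_k,\qquad r_{k,\mu}=2^{14+\mu}\ep_k\le\ep_{k-1}/2\quad(1\le\mu\le m).$$

Let $w=(a,b,z_1,z_2,z_3)\in\CC^2\times\mathcal R^3$. By {\it register $k$} of $w$ we mean the rescaled coordinate $\beta^{-k}z_i$, where $i\equiv k\pmod3$. Its $p$-component is denoted by $p^{(k)}$. The {\it instructions of level $k$} are the following $m$ vector fields $W_{k,1},\dots,W_{k,m}$ on $\CC^2\times\mathcal R^3$:
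\begin{enumerate}
\item $\pm\tilde Y^\pm_{j,i}$ and $\pm P_{j,i}$ in register $k+1$; the translations with speed $\pm\ep_k^2$ along the four real axes of $(a,b)$; and $\pm H_k$, where $H_k$ moves only $b$, with velocity
$$\ep_k^2\,\omega(p^{(k+1)})\big(e^{2\pi\mathrm i\,g(p^{(k+1)})}-1\big);$$
\item $\pm Y^\pm_{j,i}$ and $\pm\partial_{e_j}$ in register $k-1$;
\item the zero field.
\end{enumerate}
None of them depends on $a$ or $b$, and none depends on or moves register $k$.

Fix a $C^\infty$ function $\eta:\R\to[0,1]$ equal to $1$ on $[0.9,1.1]$ and to $0$ outside $(0.8,1.25)$. For $t\in\CC$, writing $u=(t-a)/r_{k,\mu}$ and $p=p^{(k)}$, put
\begin{gather*}
\Xi_{k,\mu}(t,w)=\eta(|u|)\big[\omega(p)g(p)+(1-\omega(p))\chi(-\re u)\big],\\
\mathcal K(t,w)=w+\sum_{k\ge1}\sum_{\mu=1}^m\Big(\exp\big(\kappa_k\Xi_{k,\mu}(t,w)W_{k,\mu}\big)w-w\Big).
\end{gather*}
Here $\exp(\theta W)$ is the time-$\theta$ map of $W$. The derivatives of $W_{k,\mu}$ and $\Xi_{k,\mu}$ of any fixed order are bounded, by a quantity which grows at most exponentially in $k$ and does not involve $M$. Since $\kappa_k=M^{-(k+1)^2}$, the series converges uniformly with all its derivatives. For large $M$ its $C^1$ norm is less than $\frac12$. So $\mathcal K$ is $C^\infty$, and each $\mathcal K(t,\cdot)$ is a diffeomorphism.

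\subsection{The diffeomorphism}\

The first level is periodic. Give each $n\in\Z/N_3\Z$ divisible by $4$ its own address of length $\ell_1$, and a {\it type} $\mu(n)$. The multiples of $2N_1$ have type $*$, and the others receive the types $1,\dots,m$ cyclically. Put $B_n^0=r_{1,\mu(n)}^2$ if $4\mid n$, and $B^0_n=1$ otherwise.

If $4\mid n$ and $\mu(n)\ne*$, let $\Theta_{n-1}$ be the diffeomorphism of $\CC^2\times\mathcal R^3$ obtained by running the test word of the address of $n$ in register $1$, and then $H_0$ for time $r^2_{1,\mu(n)}/\ep_0^2$. Let $\Theta_{n+1}=\Theta_{n-1}^{-1}$. All remaining $\Theta_n$ are the identity. Define
\begin{equation}\label{model}
F_n(t',t,w)=\Big(t,\ \frac{t^2-B^0_n-b}{J}-t',\ \Theta_n\big(\mathcal K(t,w)\big)\Big).
\end{equation}
From the image one recovers smoothly $t$, then $w$, then $t'$. Thus each $F_n$ is a $C^\infty$ diffeomorphism of $\CC^4\times\mathcal R^3=\R^{9D+14}$, and it preserves orientation.

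\section{Coding a TDS by instructions}

In this section and the next, $(X,T)$ is aperiodic and asymptotically $h$-expansive, with $\dim X\le d$ and $h(T,X)\le1/N_3$. We also assume that there is a continuous map $\nu:X\to\Z/N_3\Z$ with $\nu\circ T=\nu+1$.

\subsection{Cells and packets}\

For each $k\ge1$ we shall choose finitely many {\it cells of level $k$}, each with a type in $\{*,1,\dots,m\}$ and an address of length $\ell_k$. Let $X_k$ be the union of their supports and $X_0=X$. The points of $X_k\setminus X_{k+1}$ have {\it level} $k$. A point in a core of type $*$ is a {\it $k$-seed}. A point in a core of type $\mu\ne*$ is a {\it $k$-event}, and its instruction is $W_{k,\mu}$. With $G_k=2^m(d+1)C_0^2N_{k-1}$, we shall have:
\begin{enumerate}
\item[(C1)] The supports of level $k$ are disjoint. For $k\ge2$ they consist of $(k-1)$-seeds.
\item[(C2)] The $k$-events of each type form a $G_k$-syndetic set, and the $k$-seeds form a $C_0N_k$-syndetic set. The union of the supports of type $*$ is $N_k$-sparse.
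\item[(C3)] The union of the supports of level $k$ with a given address is $N_{k+1}$-sparse.
\end{enumerate}
The cells of level $1$ are the clopen sets $\nu^{-1}(n)$, $4\mid n$, with the types and addresses of section 4.

Events will execute words as follows. Take a word of instructions of level $k$ whose durations are multiples of $\kappa_k$. Cut it into steps $s_1,\dots,s_q$ of duration $\kappa_k$, called {\it slots}, and let $W_s$ be the instruction of the slot $s$. A {\it packet of level $k$} with this word is a cell $(U,K)$ together with integers
$$-N_k/8\le n_{s_1}<\dots<n_{s_q}<-N_{k-1},\qquad N_{k-1}<n'_{s_q}<\dots<n'_{s_1}\le N_k/8.$$
We require that for all $x'\in K$ the points $T^{n_s}x'$ and $T^{n'_s}x'$ be $k$-events with instructions $W_s$ and $-W_s$, in cells which do not depend on $x'$. So the word is run before time $0$ and undone afterwards. We also allow degenerate packets, called {\it marks}. A mark has one slot, with $W_s=0$ and $n_s=n_s'=0$.

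For $x'\in K$ we call $(s,x')$ an {\it occurrence} of $s$, and $T^{n_s}x',T^{n_s'}x'$ its {\it events}. The points $T^nx'$, $|n|\le N_k/8$, are said to lie {\it under} the packet {\it based} at $x'$.

All our words have total duration at most $C\ell_{k+1}$. Since $\ell_{k+1}=O(k^3\log M)$, we have $N_{k-1}+C\ell_{k+1}G_k/\kappa_k\le N_k/8$. By (C2) and the openness of cores, for any such word and any point the times can be chosen so that every cell supported close enough to that point becomes a packet.

Once all packets of level $k$ are chosen, we attach to their slots continuous functions $f_s$ such that:
\begin{enumerate}
\item[(F1)] $f_s>2d+1$ on $U$, and $f_s<-2d-1$ outside $\operatorname{int}K$.
\item[(F2)] If $f_{s_{i+1}}(x)>-1$ then $f_{s_i}(x)>1$.
\item[(F3)] For each $x$, at most $d$ pairs $(n,s)$, with $|n|\le N_{k+2}$ and $s$ of level $k$, satisfy $|f_s(T^nx)|\le2d+1$.
\end{enumerate}
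To get them, take for each packet a continuous function $u$ equal to $q+1$ on $U$ and to $0$ outside $\operatorname{int}K$. Approximate all the functions $u-i$ simultaneously, within $\frac14$, by Lemma \ref{generic}. Then multiply by a large constant.

\subsection{The inductive construction}\

Choose $\operatorname{diam}X=\delta_0\ge\delta_1\ge\cdots$, positive and tending to $0$, such that
$$h^*_T(2\delta_{k-1})<h_k:=(100C_0G_k)^{-1}.$$
For $k=1$ this holds because $h(T,X)\le1/N_3$. For $k\ge2$ we use asymptotic $h$-expansiveness. {\it Stage $k$} starts from the cells of level $k$ and the packets of lower levels. It produces three kinds of packets of level $k$, and the cells of level $k+1$.

\medskip
\noindent{\bf Letters.} These control the slots of level $k-1$, so there are none for $k=1$. For $k\ge2$ apply Lemma \ref{tracks} to the functions $f_s$ of level $k-1$, with $R=N_k$. This is allowed by (F3). Use a cover so fine that each cell belongs to a single slot $s$, can be made a packet, and has support in $\{|f_s|<2\}$ and in one of the sets $\{f_s<1\}$, $\{f_s>-1\}$. Choose the sign $-$ or $+$ accordingly. The cell becomes a {\it letter for $s$}. Its word is the writing word on its track, in register $k-1$, with this sign and with the addresses of the two events of $s$.

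\medskip
\noindent{\bf Wrappers.} Let $A$ be the open set of $k$-seeds lying under no letter of level $k$, and put $G=(d+1)C_0N_k$. An orbit segment of length $G$ contains at least $d+1$ seeds. By (F3) and sparseness, at most $d$ of them lie under letters. So $A$ is $G$-syndetic.

For $\mu=1,\dots,m$ in turn apply Lemma \ref{select} with $N=2^\mu G$, give the resulting cells the type $\mu$, and remove their supports from $A$. What remains is open and $2^\mu G$-syndetic. A last application, with $N=N_{k+1}$, gives the cells of type $*$. These are the cells of level $k+1$. By Lemma \ref{marker}, $X$ is covered by at most $2^{\ell_{k+1}}$ open $N_{k+2}$-sparse sets. We take each support inside one of them and assign addresses accordingly. Then (C1)--(C3) hold at level $k+1$, and also:
\begin{enumerate}
\item[(C4)] No point of $X_{k+1}$ lies under a letter of level $k$.
\end{enumerate}
Each cell $\alpha$ of level $k+1$, taken small enough, becomes a packet of level $k$, called a {\it wrapper}. If $\alpha$ has type $\mu$ and $r=r_{k+1,\mu}$, its word consists of:
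\begin{enumerate}
\item the {\it correction}, which translates $(a,b)$ by a vector $E_\alpha\in\kappa_k\ep_k^2\Z^4$ with $|E_\alpha|\le\ep_k^2/2$, one real axis at a time;
\item the {\it descent}, which decreases $\re b$ by $\ep_k^2-r^2$;
\item only if $\mu\ne*$: the test word of the address of $\alpha$ in register $k+1$, followed by $H_k$ for time $r^2/\ep_k^2$.
\end{enumerate}
The vectors $E_\alpha$ will be specified in Proposition \ref{tuning}, using only the earlier stages. There each $k$-seed is given a neighborhood and a vector. Each $\alpha$ is taken inside one of these neighborhoods and inherits its vector. The results of this section hold for any choice.

\medskip
\noindent{\bf Marks.} Apply Lemma \ref{colour} with $\delta=\delta_{k-1}$, $\delta'=\delta_k$ and $h=h_k$. Put $\ell=\lceil2nh_k\rceil$ and $R=(2\ell+2)G_k$, and take $n$ so large that $3C_0R\le n$. Apply Lemma \ref{select}, with $N=3R$, to the set of $k$-events with zero instruction. Call the resulting cells {\it records}. Their cores form an $n$-syndetic set.

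We take each record inside a labelled member of the cover, with label $\lambda_1\cdots\lambda_\ell$ say. We also take it so small that there are times $n_0=0$ and
$$n_i\in\big[(2i+\lambda_i)G_k,\ (2i+\lambda_i+1)G_k\big),\qquad1\le i\le\ell,$$
at each of which its support lies in a single core of level $k$ with zero instruction. Its $\ell+1$ images under the maps $T^{n_i}$ are declared to be marks. This ends stage $k$.

\medskip
At each level a point lies under at most one based wrapper, and under at most one based letter on each track. Wrappers, marks and the different tracks use disjoint sets of instructions. Hence every point is an event of at most one occurrence of one slot.

\subsection{Values of slots}\

Let $0\le L\le\infty$, and keep only the packets of levels at most $L$. A {\it valuation of depth $L$} assigns to each slot a continuous function $\xi_s:X\to[0,1]$, equal to $0$ on $\{f_s\le-1\}$ and to $1$ on $\{f_s\ge1\}$. For slots of level $L$ we require $\xi_s=\chi\circ f_s$. By (F2), the values along a packet have the form $1,\dots,1,\theta,0,\dots,0$, and only $\theta$ can depend on the valuation. By (F1) they all equal $1$ on the core and $0$ off the interior of the support. Put $\xi(x)=\xi_s(x')$ if $x$ is an event of $(s,x')$, and $\xi(x)=0$ if there is no such occurrence.

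An occurrence $(s,x')$ is {\it open} at $T^nx'$ if $n_s<n\le n_s'$. For $1\le k\le L$ let $\Pi_k(x)$ be obtained by applying the maps $\exp(\kappa_k\xi_s(x')W_s)$, over the occurrences of level $k$ open at $x$, in the order in which they were opened. For each packet this runs an initial part of its word. The contributions of different packets commute, and $\Pi_k(x)$ depends continuously on $x$. Put $\Pi_0(x)=\Theta_{n-1}$ if $\nu(x)\in\{n,n+1\}$ with $4\mid n$, and $\Pi_0(x)=\mathrm{id}$ otherwise. Define
$$w(x)=\Pi_0(x)\circ\Pi_1(x)\circ\dots\circ\Pi_L(x)(0),$$
as a limit of finite compositions if $L=\infty$.

For $k\ge1$ let $z^k(x)$ be the content of register $k$ just after $\Pi_{k-1}(x)$ has been applied ($z^k=0$ for $k>L+1$). It arises from $\beta^3z^{k+3}(x)$ by the writing words in $\Pi_{k+1}(x)$, followed by the test word in $\Pi_{k-1}(x)$. So Lemma \ref{address} applies, by downward induction, and gives $\|z^k\|\le2D+1$ and
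\begin{equation}\label{content}
e_j^k=\beta^3e_j^{k+3}\pm\theta_j,\qquad p^k=\beta^3p^{k+3}+\sum\theta_{j,i}\,\psi(e^k_j).
\end{equation}
Here $\theta_j$ is the time for which $\pm\partial_{e_j}$ runs in $\Pi_{k+1}(x)$. The signs and the range of summation do not depend on the values of the slots. Note also that $\Pi_k(x)$ moves each of $a$ and $b$ by at most $2\ep_k^2$.

\begin{lem}\label{orbit}
For every valuation, $w$ and the $z^k$ are well defined and continuous. Moreover:
\begin{enumerate}
\item If $x\in X_k$, then register $k$ of $w(x)$ equals $z^k(x)$.
\item If $x$ is a $k$-event with instruction $W$, then $w(Tx)=\exp(\kappa_k\xi(x)W)w(x)$. If $x$ is not an event, then $w(Tx)=\Theta_{\nu(x)}w(x)$.
\end{enumerate}
\end{lem}
\begin{proof}
Convergence is an issue only for $L=\infty$. By \eqref{content}, the coordinates $e^k_j$ and $p^k$ of the finite compositions converge uniformly. Hence so do $a$ and $b$. Let $\lambda_k$ be the upper limit of the uniform distance between the $y$-coordinates of $z^k$ in two finite compositions, as both lengths tend to infinity. The convergence of the $e$-coordinates and the last assertion of Lemma \ref{address} give $\lambda_k\le\beta^3\lambda_{k+3}$. Since $\lambda_k\le4$ for all $k$, all $\lambda_k$ vanish.

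Let $x\in X_k$. By (C1) and (C4), no letter contributes to $\Pi_l(x)$ for $l<k$. For $l\le k-2$ the point $x$ is an $(l+1)$-seed, so $\Pi_l(x)$ is a translation of $(a,b)$. This gives (1). The map $\Pi_{k-1}(x)$ only acts on register $k$ and adds functions of that register to $(a,b)$. Thus $\Pi_0(x),\dots,\Pi_{k-1}(x)$ commute with the instructions of level $k$.

If $x$ is a $k$-event, then only $\Pi_k$ changes from $x$ to $Tx$. Since the slots of a packet are closed in reverse order, $\Pi_k(Tx)=\exp(\kappa_k\xi(x)W)\Pi_k(x)$. If $x$ is not an event, then only $\Pi_0$ can change, and $\Pi_0(Tx)=\Theta_{\nu(x)}\Pi_0(x)$. This gives (2).
\end{proof}

The next lemma says that a letter reaches exactly the events it is addressed to.

\begin{lem}\label{deliver}
Let $1\le k<L$, $x\in X_k$ and $p=p^k(x)$. If $x$ is not an event of an occurrence of level $k$, then $\omega(p)=0$. If $x$ is an event of an occurrence $(s,x')$ of level $k$, then:
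\begin{enumerate}
\item When $\omega(p)>0$, we have $g(p)=0$ if $f_s(x')\le-1$, and $g(p)=1$ if $f_s(x')\ge1$.
\item If $|f_s(x')|\le1$, then $\omega(p)=1$, and $p^k$ has the same value at both events of $(s,x')$.
\end{enumerate}
\end{lem}
\begin{proof}
Any test in $\Pi_{k-1}(x)$ is that of the address of $x$. A letter of level $k+1$ over $x$ carries the addresses of two events within time $N_{k+1}$ of $x$. By (C3), such an address is that of $x$ only if the event is $x$ itself. In the first case, therefore, the sum in \eqref{content} is empty and $\|p\|\le1/100$. In the second case the test is complete, because $x$ lies in a core, and
$$p=\beta^3p^{k+3}(x)+\sum\psi(e_j^k(x)).$$
The sum is over the tracks of the letters for $s$ based at $x'$, each counted twice if $s$ is a mark. All slots of these letters are open at $x$, as $|n_s|,|n_s'|<N_k$.

If $f_s(x')\le-1$, these letters all have sign $-$, so $|p_1|\le1/100$. Then $\omega(p)>0$ forces $p_0-p_1>\frac16$, that is, $g(p)=0$. The case $f_s(x')\ge1$ is symmetric.

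If $|f_s(x')|\le1$, then $x'$ lies in the core of one of these letters. So $p_0+p_1\ge0.98$ and $\omega(p)=1$. There is no event of level greater than $k$ between the two events of $(s,x')$. For a mark this is trivial, and for a letter it is (C4). For a wrapper, the only $k$-seed in between is $x'$, which by (F1) lies outside the core of its cell. Thus the maps $\Pi_l$, $l>k$, are the same at the two events, and so are $e^k_j$ and $p^{k+3}$.
\end{proof}

Call a valuation {\it consistent} if each slot $s$ of level $k<L$ satisfies
\begin{equation}\label{consistent}
\xi_s(x')=g\big(p^k(T^{n_s}x')\big)\quad\text{whenever }|f_s(x')|\le1.
\end{equation}

\begin{prop}\label{values}
For each $L$ there is a unique consistent valuation $\xi^L$. If $L<L'\le\infty$ and $s$ has level $k\le L$, then $\|\xi_s^L-\xi_s^{L'}\|_\infty\le C(2\beta)^{L-k}$.
\end{prop}
\begin{proof}
By Lemma \ref{deliver}, the right side of \eqref{consistent} is $0$ where $f_s=-1$ and $1$ where $f_s=1$. So it defines a self-map of the space of valuations, which is complete for the supremum distance.

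Compare two valuations, and let $\Delta_k$ be their distance on level $k$, with $\Delta_0=0$. At a given base point they differ in at most one slot of each packet. Writing $\delta$ for differences, \eqref{content} gives
\begin{align*}
\|\delta e^k\|&\le\beta^3\|\delta e^{k+3}\|+\kappa_{k+1}\Delta_{k+1},\\
\|\delta p^k\|&\le\beta^3\|\delta p^{k+3}\|+C\|\delta e^k\|+C\kappa_{k-1}\Delta_{k-1}.
\end{align*}
At $k$-events the last term is absent, since the test is complete. By iteration, the right side of \eqref{consistent} changes by at most $C\sum_{i>k}\kappa_i\Delta_i$. For large $M$ the map is therefore a contraction.

For $\xi^L$ and $\xi^{L'}$ the same inequalities hold when $k<L$, while $\|\delta z^k\|\le C$ for $k\ge L$. Hence
$$\Delta_k\le C(2\beta)^{L-k}+C\sum_{k<i\le L}\kappa_i\Delta_i\qquad(k\le L).$$
For large $M$ we have $C\sum_{i\ge1}\kappa_i\beta^{-i}\le\frac12$, and downward induction on $k$ finishes the proof.
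\end{proof}

For $\xi=\xi^\infty$, Lemma \ref{deliver} shows that every $x$ of level $k\ge1$ satisfies, with $p=p^k(x)$,
\begin{equation}\label{read}
\omega(p)>0\ \Rightarrow\ g(p)=\xi(x),\qquad\omega(p)<1\ \Rightarrow\ \xi(x)\in\{0,1\}.
\end{equation}
Let $I_k(x)$ be the set of $n\in\Z$ such that $T^nx$ is a $k$-event with zero instruction and $\xi^\infty(T^nx)>0$.

\begin{lem}\label{inject}
If $I_k(x)=I_k(y)$ for all $k\ge1$, then $x=y$.
\end{lem}
\begin{proof}
We show by induction that $\sup_i\dist(T^ix,T^iy)\le\delta_k$. This is clear for $k=0$. Let $k\ge1$, and use the notation from the construction of the marks. Suppose that $T^ix$ lies in the core of a record. Then $i+n_0,\dots,i+n_\ell$ belong to $I_k(x)=I_k(y)$, and they lie within distance $R$ of each other. Along the orbit of $y$, marks coming from different visits to records are more than $2R$ apart. So these $\ell+1$ times are exactly the marks of one visit.

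Hence $T^iy$ lies in the support of a record with the same times $n_0,\dots,n_\ell$, and thus with the same label. Lemma \ref{colour} gives $\dist_n(T^ix,T^iy)\le\delta_k$. Since the cores of the records form an $n$-syndetic set, the induction is complete.
\end{proof}

\section{Each coded orbit is an orbit of the model}

In this section we choose the corrections so that \eqref{henon} has a solution displaying the values $\xi$.

Fix a depth $L$ and its consistent valuation. For $0\le k\le L$ let $(a_k(x),b_k(x))$ be the displacement of $(a,b)$ which $\Pi_k(x)$ produces when the velocity of $H_k$ is replaced by
$$\ep_k^2\big(e^{2\pi\mathrm i\,\xi(x')}-1\big).$$
Here $x'$ is the base of the wrapper of level $k$ over $x$; for $k=0$ it is the $1$-event among $x,T^{-1}x$. We have $|a_k|,|b_k|\le2\ep_k^2$. Let $\rho(x)^2$ be $B^0_{\nu(x)}$ minus the total descent run by the wrappers based at $x$, with $\rho\ge0$. Put
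$$a^L=\sum_{k\le L}a_k,\qquad B^L=B^0_\nu+\sum_{k\le L}b_k,\qquad\zeta^L=\rho\,e^{\pi\mathrm i\,\xi}.$$
For $k\le L+1$ we have $\rho\le\ep_{k-1}$ on $X_k$, and $\rho=r_{k,\mu}$ at $k$-events of type $\mu$. Each level contributes continuously, so all three functions are continuous.

Evaluate these functions along the orbit of $x$. Put $S_j=\{n:T^nx\in X_j\}$ for $j\le L+1$, and $S_j=\emptyset$ for larger $j$. By (C1) and (C2) we obtain a configuration $\cD^L(x)$.

For $L=\infty$ the replacement of the velocity changes nothing. Indeed, suppose that $H_k$ runs for a positive time in $\Pi_k(x)$. Then the test is complete at both $x$ and $x'$, and no event of level greater than $k+1$ separates these points. So $p^{k+1}(x)=p^{k+1}(x')$, and \eqref{read} applies at $x'$. Therefore
\begin{equation}\label{ab}
\text{the }(a,b)\text{-component of }w(x)\text{ is }\big(a^\infty(x),\,B^\infty(x)-B^0_{\nu(x)}\big).
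\end{equation}

Let $L<L'$. By Proposition \ref{values}, for $k\le L$ the functions $a_k,b_k$ change by $O(\ep_k^2(2\beta)^{L-k})$ from depth $L$ to depth $L'$. Since $2\beta=\ep^2/2$,
\begin{equation}\label{stable}
\|a^L-a^{L'}\|_\infty+\|B^L-B^{L'}\|_\infty\le C\ep_L^2.
\end{equation}
Likewise $|\zeta^L-\zeta^{L'}|\le C(2\beta)^{L-i}\ep_i$ at points of level $i\le L$. Fix $i_0\ge1$, depending only on $d$, such that $|a^L-a^{L'}|$ and $|\zeta^L-\zeta^{L'}|$ are at most $\ep_i/100$ at points of level $i\le L-i_0$. Put $j(k)=\max\{k-i_0,0\}$, and note that $\sigma_{j(k)}=O(J\ep_k^2)$.

If $x$ is a $k$-seed and $\cD^{k-1}(x)$ is tuned, we define the {\it error}
$$\cE_k(x)=\big(c_0^{j(k)}-a^{k-1}(x),\ \ v_0^{j(k)}+\ep_k^2-B^{k-1}(x)\big)\in\CC^2,$$
using the critical point and value of $\cD^{k-1}(x)$ at the index $0$. It involves only the stages before $k$.

\begin{prop}\label{tuning}
There are constants $C_1,C_2$ such that, for small $\tau$, the stages can be carried out with
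\begin{equation}\label{rule}
|\cE_k-E_\alpha|\le C_1\tau\ep_k^2\ \text{ on the support of }\alpha,\qquad|\cE_k|\le C_2\tau\ep_k^2,
\end{equation}
for all $k\ge1$ and all cells $\alpha$ of level $k+1$. All configurations $\cD^L(x)$, $0\le L\le\infty$, are then tuned.
\end{prop}
\begin{proof}
Suppose that the stages $k\le L$ have been carried out with \eqref{rule}, and that the configurations of all smaller depths are tuned. Steps 1--3 show that those of depth $L$ are tuned and, if $L<\infty$, that stage $L+1$ can be carried out. The constant $C_1$ comes from Step 3, where it is independent of $C_2$. The constant $C_2$ then comes from Step 2.

\medskip
\noindent{\bf Step 1.} We prove that $\cD^L(x)$ is tuned at level $i$, by induction on $i\le L+1$. As $x$ is arbitrary, it suffices to consider the index $0$. We claim that, if this index has level $i$,
\begin{equation}\label{own}
\sum_{l<i}a_l(x)-c_0^i=O(\tau\ep_i^2),\quad B^0_{\nu(x)}+\sum_{l<i}b_l(x)-v_0^i-\zeta(x)^2=O(\tau\ep_i^2).
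\end{equation}
For $i=0,1$ this is clear. Indeed, $c_0^i,v_0^i=O(J)$, and the remaining terms cancel exactly.

Let $i=k+1\ge2$, and let $x$ lie in the support of a cell $\alpha$ of level $k+1$. For $l<k$ the numbers $a_l(x),b_l(x)$ are the same in depths $k-1$ and $L$, because $x$ is an $(l+1)$-seed. By Lemma \ref{compare}, \eqref{stable} and the choice of $i_0$, the functions $Q_0^{j(k)}$ of $\cD^{k-1}(x)$ and $\cD^L(x)$ differ by $O(J\ep_k^2)$. Now use \eqref{lag} and the first half of \eqref{rule}. For $j(k)\le j\le k+1$ we obtain, in $\cD^L(x)$,
\begin{equation}\label{key}
\Big|\Big(c_0^j-\sum_{l<k}a_l(x),\ v_0^j+\ep_k^2-B^0_{\nu(x)}-\sum_{l<k}b_l(x)\Big)-E_\alpha\Big|\le C_3\tau\ep_k^2,
\end{equation}
where $C_3$ does not depend on $C_2$. By \eqref{rule}, $E_\alpha=O(\tau\ep_k^2)$. So, if the index $0$ has level $k+1$, the wrapper based at $x$ gives
$$a_k(x)=O(\tau\ep_k^2),\qquad b_k(x)=\zeta(x)^2-\ep_k^2+O(\tau\ep_k^2).$$
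Here we used that $\xi(x)\ne0$ only if $x$ is in the core, where the whole word is run. Together with \eqref{key} this proves \eqref{own}.

It remains to bound the terms with $l\ge i$. If $i=0$, or if the cell of level $i$ containing $x$ is not of type $*$, then $|\zeta(x)|\ge2^{15}\ep_i$. If that cell is of type $*$, then by (C2) no wrapper of level $i$ lies over $x$. In this case $a_i(x)=b_i(x)=0$, while $|\zeta(x)|\ge2^{15}\ep_{i+1}$. In both cases $\sum_{l\ge i}|a_l(x)|$ and $\sum_{l\ge i}|b_l(x)|$ are at most $2^{-28}|\zeta(x)|^2$. For small $\tau$ the configuration is therefore tuned at level $i$.

\medskip
\noindent{\bf Step 2.} We bound $\cE_{L+1}$. We have $\cE_1=0$, since $j(1)=0$. Let $L\ge1$, and let $x$ be an $(L+1)$-seed in the cell $\alpha$. Then
$$(a_L(x),b_L(x))=E_\alpha+(0,\ep_{L+1}^2-\ep_L^2).$$
So \eqref{key}, with $k=L$ and $j=j(L+1)$, says that $|\cE_{L+1}(x)|\le C_3\tau\ep_L^2$. We take $C_2=C_3\ep^{-2}$.

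\medskip
\noindent{\bf Step 3.} We show that $\cE_{L+1}$ is almost continuous. Put $j=j(L+1)$, and let $x_n\to x$ be $(L+1)$-seeds. Along a subsequence, the neighbors $q^\pm$ of $0$ in the set $S_j$ of $\cD^L(x_n)$ are constant, and the functions $Q_0^j(0,\cdot,0)$ of $\cD^L(x_n)$ converge locally uniformly. As $X_j$ is closed, $q^\pm$ also lie in the set $S_j$ of $\cD^L(x)$.

A limit of admissible solutions on $(q^-,0)\cup(0,q^+)$ is admissible for $\cD^L(x)$. Hence, at each $u$, the limit function equals a value $Q^j_0(u_-,u,u_+)$ of $\cD^L(x)$. By \eqref{lag} this is within $3\sigma_j$ of $Q^j_0(0,u,0)$. Since $a^L$ and $B^L$ are continuous, it follows that
$$|\cE_{L+1}-\cE_{L+1}(x)|\le CJ\ep_{L+1}^2$$
on a neighborhood of $x$. We give $x$ this neighborhood and a vector of $\kappa_{L+1}\ep_{L+1}^2\Z^4$ nearest to $\cE_{L+1}(x)$. For small $\tau$ this vector has norm at most $\ep^2_{L+1}/2$, by Step 2. Stage $L+1$ then satisfies \eqref{rule}, with $C_1$ depending only on $d$.
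\end{proof}

\begin{prop}\label{embed}
There is a continuous map $\iota:X\to\R^{9D+14}$ which is injective on $\nu^{-1}(0)$ and satisfies $\iota(Tx)=F_{\nu(x)}(\iota(x))$. Its values lie in a ball depending only on $d$.
\end{prop}
\begin{proof}
For finite $L$ we have $S_{L+2}=\emptyset$, so $\cD^L(x)$ has an admissible solution on $\Z$ by Lemma \ref{eliminate}. The functions $a^L,B^L,\zeta^L$ converge pointwise to $a^\infty,B^\infty,\zeta^\infty$. A subsequential limit of these solutions is thus admissible for $\cD^\infty(x)$, and by Lemma \ref{eliminate} it is the only admissible solution. Let $t(x)$ be its value at $0$. By uniqueness the solution is $(t(T^nx))_n$. Since admissibility is a closed condition, uniqueness also shows that $t$ is continuous. Put
$$\iota(x)=\big(t(T^{-1}x),\,t(x),\,w(x)\big),$$
with $w$ of depth $\infty$. We claim that
\begin{equation}\label{bits}
\Xi_{k,\mu}(t(x),w(x))=\begin{cases}\xi(x)&\text{if $x$ is a $k$-event of type $\mu$,}\\0&\text{otherwise.}\end{cases}
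\end{equation}

Write $u=(t(x)-a^\infty(x))/r_{k,\mu}$. By admissibility, $\eta(|u|)\ne0$ implies $r_{k,\mu}/2<|\zeta(x)|<2r_{k,\mu}$. So we may assume that $x$ has level $k$. Then $p^{(k)}=p^k(x)$ by Lemma \ref{orbit}. If $x$ is not an event of an occurrence, then $\xi(x)=0$, $\omega(p^{(k)})=0$ and $\re u>0$. Both sides of \eqref{bits} then vanish.

Otherwise $|\zeta(x)|=r_{k,\mu'}$, where $\mu'$ is the type of $x$. So $\eta(|u|)$ is $1$ for $\mu=\mu'$ and $0$ for $\mu\ne\mu'$. Let $\mu=\mu'$. If $\xi(x)\in\{0,1\}$, then $|u-(-1)^{\xi(x)}|\le\frac1{10}$, and hence $\chi(-\re u)=\xi(x)$. Now \eqref{bits} follows from \eqref{read}.

By \eqref{bits} and Lemma \ref{orbit}, $w(Tx)=\Theta_{\nu(x)}(\mathcal K(t(x),w(x)))$. Together with \eqref{henon} and \eqref{ab}, this is the identity $\iota(Tx)=F_{\nu(x)}(\iota(x))$.

Finally, let $\nu(x)=\nu(y)$ and $\iota(x)=\iota(y)$. As the maps $F_n$ are invertible, $\iota(T^nx)=\iota(T^ny)$ for all $n\in\Z$. By \eqref{bits}, $I_k(x)=I_k(y)$ for all $k$. Lemma \ref{inject} gives $x=y$.
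\end{proof}

\section{Each aperiodic finite-dimensional \HUL\ TDS is smoothable}

We can now answer Questions \ref{q2} and \ref{q1} for aperiodic systems.

\begin{thm}\label{universal}
Let $d\ge1$ and $N=9d^2(d+1)+14$. There is a compactly supported $C^\infty$ diffeomorphism $F$ of $\R^N$ with the following property. For each $q\in\N$, every aperiodic asymptotically $h$-expansive TDS of dimension at most $d$ and entropy at most $q$ embeds in $F^q$.
\end{thm}
\begin{proof}
The composition $F_{N_3-1}\circ\dots\circ F_0$ of the maps \eqref{model} is an orientation-preserving diffeomorphism of $\R^N$, so it is isotopic to the identity. By isotopy extension it agrees, on the ball of Proposition \ref{embed}, with a compactly supported diffeomorphism $F$.

Let $(X,T)$ be as in the statement. Form the tower $\hat X=X\times\{0,\dots,qN_3-1\}$, where $\hat T(x,i)=(x,i+1)$ below the top and $\hat T(x,qN_3-1)=(Tx,0)$. It is aperiodic and asymptotically $h$-expansive, has dimension at most $d$, and has entropy at most $1/N_3$. Apply Proposition \ref{embed} with $\nu(x,i)=i\bmod N_3$. Then $x\mapsto\iota(x,0)$ embeds $(X,T)$ in $F^q$.
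\end{proof}

Being compactly supported, $F$ can be placed in a chart of any $N$-manifold. The iterate cannot be avoided, since $F$ has finite entropy.

\begin{thm}\label{main}
For an aperiodic TDS $(X,T)$ the following are equivalent.
\begin{enumerate}
\item $(X,T)$ is smoothable.
\item $(X,T)$ embeds in a $C^\infty$ self-map of a closed manifold.
\item $X$ is finite-dimensional and $(X,T)$ is asymptotically $h$-expansive.
\item $X$ is finite-dimensional and $(X,T)$ is \HUL.
\item $X$ is finite-dimensional and $(X,T)$ has a principal symbolic extension.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (1) implies (2). By Buzzi's theorem \cite{Bu}, (2) implies (3). By Theorem \ref{universal}, (3) implies (1). Finally, (3) is equivalent to (4) by \cite[Theorem 7.7]{HYZ}, and to (5) by \cite[Theorem 8.6]{BD}.
\end{proof}

\begin{cor}
Let $(X,T)$ be a TDS with $\dim X\le d$.
\begin{enumerate}
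\item If it is aperiodic and has zero entropy, then it embeds in the diffeomorphism $F$ of Theorem \ref{universal}.
\item If it is aperiodic and uniquely ergodic, then it is smoothable iff it has finite entropy.
\item With or without periodic points, it is \HUL\ iff its product with the dyadic odometer is smoothable.
\end{enumerate}
\end{cor}
\begin{proof}
(1) holds because $h_T^*(\delta)\le h(T,X)$.

(2) Smoothable systems have finite entropy. Conversely, by the tail variational principle \cite{Do}, a TDS of finite entropy is asymptotically $h$-expansive iff its entropy structure converges uniformly on the invariant measures. This is automatic when there is only one invariant measure.

(3) The odometer is an aperiodic isometry of a Cantor set. So the product is aperiodic and finite-dimensional, and it is asymptotically $h$-expansive iff $(X,T)$ is.
\end{proof}

We end by showing that aperiodicity cannot be dropped from Theorem \ref{main}. The argument is that of Shub and Sullivan \cite{SS}.

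\begin{ex}\label{ex}
There is a countable TDS, hence a zero-dimensional \HUL\ one, which embeds in no $C^1$ self-map of a manifold.
\end{ex}

Take countably many cycles of each prime length, and add a fixed point at infinity. Suppose that this TDS embeds in a $C^1$ map $f$, and let $A$ be the derivative of $f$ at the fixed point. Fix a prime $p$. For points $x$ of period $p$ tending to the fixed point we have, in a chart,
\begin{align*}
0&=\sum_{i=0}^{p-1}\big(f^i(f(x))-f^i(x)\big)\\
&=(I+A+\dots+A^{p-1})(f(x)-x)+o(|f(x)-x|).
\end{align*}
So $I+A+\dots+A^{p-1}$ is singular, and a primitive $p$-th root of unity is an eigenvalue of $A$. This cannot hold for every prime.

\medskip
We do not know which conditions at the periodic points characterize smoothability in general, nor whether $F$ can be replaced by a real-analytic diffeomorphism of a closed manifold.

\end{document}
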